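# Non-uniqueness of self-similar solutions of the two-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homogeneous initial vorticity does not determine a unique self-similar solution of the unforced planar Euler equations. For every $N$ and every $a<1$ close enough to $1$, there is a smooth function $g$ on the circle such that the vorticity $|x|^{-1-a}g(\theta)$ has at least $N$ distinct, exactly self-similar, Lagrangian evolutions.

## 1. Introduction

Consider
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0\quad\text{in }\mathbb R^2,\tag{1.1}$$
with initial vorticity $\omega_g=r^{-1-a}g(\theta)$, where $0<a<1$. Put
$$b=1-a,\qquad \beta=\frac1{1+a},\qquad \delta=2\beta-1=\beta b .$$
A self-similar flow has the form
$$\omega(t,x)=t^{-1}\Omega(x/t^\beta),\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.$$

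We call $\Omega\in L^{2/(1+a),\infty}(\mathbb R^2)$ a *solution with datum $g$* if

- $u\in C([0,\infty);L^2_{\rm loc})$ solves (1.1) in distributions with $u(0)=K*\omega_g$, and
- $\omega(t)$ is the transport of $\omega_g$ by the measure-preserving regular Lagrangian flow of $u$.

In particular, such solutions are renormalized and preserve the distribution of vorticity.

### The problem and previous results

Can one homogeneous datum have two self-similar solutions? The question goes back to Pullin's computations for vortex sheets [P] and to Elling's work [E]. For the data $\omega_g$ it was put forward, with numerical evidence, by Bressan–Murray [BM] and Bressan–Shen [BS]. Tesdall and Sanders [TS] recently re-examined that evidence and found only one tested parameter pair that may support it. Choi and Coiculescu [CC] state the question and construct profiles with several sinks.

*Existence.* Perturbative spiral solutions were constructed in [E, SWZ, C3]. Choi [C1] proved existence for arbitrary large data. Hou, Qin, Song and Zhang [H1] gave a Lagrangian construction that allows rough $g$. Both produce solutions in the class above, and neither proves multiplicity. For constant $g$, Binz and Coiculescu [BC] prove uniqueness among renormalized $L^1\cap L^p$ perturbations.

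*Non-uniqueness.* Vishik [V] proved non-uniqueness with a force. Without a force, Bruè, Colombo and Kumar [BCK] proved it for vorticity in $L^p$ with $p$ near $1$. Choi [C2], Coiculescu [Co], and Hou–Qin–Song–Zhang [H2] recently reached every finite $p$. The data in these unforced results are not homogeneous, and the solutions are not self-similar. A further construction, around a discretely self-similar background, is announced in [BC].

To my knowledge, no datum $\omega_g$ was known to have two self-similar solutions.

**Theorem.** *For every $N\ge2$ there is $a_N<1$ with the following property. For each $a\in(a_N,1)$ there is $g\in C^\infty(\mathbb S^1)$ for which there are at least $N$ distinct solutions with datum $g$.*

The datum and the solutions are odd in both coordinates. The theorem answers the question above, but does not treat the particular two-wedge datum of [BS], nor all values of $a$.

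### Method

The starting point is the key idea of [C1]. Transport by *any* self-similar incompressible drift respects the critical Lorentz bound. So a self-similar solution can be found, without smallness, as a fixed point in a weak-\* compact convex set. We use this idea in the Lagrangian form of [H1]. The new step is to take one fixed point for many profiles *and their common datum*.

Section 3 constructs a background flow with strong strain along an irrotational symmetry axis. At a suitable point of this axis, a tiny vortex pair can swim against the incoming similarity flow and remain stationary. It must be fed by a thin stream of vorticity from infinity, as in the heuristic fed-vortex model of Brown and Michael. Section 4 shows that one stream can sustain one pair, or two, or any number up to a prescribed bound. Section 5 couples the pairs to the background.

## 2. Preliminaries

"Odd" means odd in each coordinate, and $Q$ is the open first quadrant. Let $\mathcal M$ be the space of odd functions with
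$$\|F\|:=\sup_E|E|^{-b/2}\int_E|F|<\infty .$$
This is a norm for $L^{2/(1+a),\infty}$. Bounded subsets of $\mathcal M$ carry the weak-\* topology. We metrize it by the pre-Hilbert norm $|F|_*^2=\sum_k2^{-k}\langle F,\phi_k\rangle^2$, with $(\phi_k)$ dense in the unit ball of the predual. Closed balls are compact.

For $F\in\mathcal M$ write $U=K*F=\nabla^\perp\psi$ with $\psi$ odd, and put
$$V=V[F]=U-\beta y,\qquad q=\psi+\beta y_1y_2 .$$
The Calderón–Zygmund, Sobolev and trace inequalities give
$$\|\nabla U\|+\|U\|_{L^{2/a,\infty}}+[\psi]_{C^b}\le C_a\|F\|,\qquad \int_S|U|\le C_a\|F\|\,|S|^b\tag{2.1}$$
for every segment $S$. Weak-\* convergence of $F$ implies convergence of $U$ in $L^2_{\rm loc}$, and of $\psi$ locally uniformly. If $F\le0$ in $Q$, then $\psi$ is nonnegative and superharmonic there.

**The transport map.** The field $t^{\beta-1}U(x/t^\beta)$ is divergence free and lies in $L^\infty_tW^{1,1}_{\rm loc}\cap L^\infty_t(L^1+L^\infty)$. By DiPerna–Lions theory [DL], it has a unique, a.e. invertible, measure-preserving regular Lagrangian flow $X$ from time $0$. Under $L^1_{\rm loc}$ convergence of such fields with uniform bounds, the flows and their inverses converge locally in measure; see also [H1, §2].

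Define $T_g(F)=\omega_g\circ X(1,\cdot)^{-1}$ for continuous odd $g$. Then
$$\|T_g(F)\|=\|\omega_g\|,\tag{2.2}$$
and $(g,F)\mapsto T_g(F)$ is continuous into $L^1_{\rm loc}$ for uniform convergence of $g$ and weak-\* convergence of $F$. By uniqueness, the flow preserves $Q$ and commutes with scaling. Hence, for a.e. *label* $\theta$, the curve $Y_\theta(s)=X(1,e^{-\beta s}e^{i\theta})$ satisfies
$$\dot Y_\theta=V(Y_\theta),\qquad e^{\beta s}Y_\theta(s)\to e^{i\theta}\quad(s\to-\infty).$$
In the coordinates $y=Y_\theta(s)$,
$$dy=\beta e^{-2\beta s}ds\,d\theta,\qquad T_g(F)=e^sg(\theta),\qquad T_g(F)\,dy=\beta e^{-\delta s}g(\theta)\,ds\,d\theta .\tag{2.3}$$
Integrating $\frac d{ds}\big(e^{-\delta s}\phi(Y_\theta)\big)$ gives
$$\int T_g(F)\,(V\cdot\nabla\phi-\delta\phi)=0\tag{2.4}$$
for each test function $\phi$ for which the integral converges absolutely. The same holds with the integral restricted to $Q$.

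**The nonlinear term.** Let $K_\nu=e^{\nu\Delta}K$ for $\nu\ge0$, so that $|K_\nu|\le|K|$. Following Delort [D] and Schochet [S], for a test field $\mathbf w$ put
$$\mathcal B_\nu(F,\mathbf w)=\frac12\iint K_\nu(x-y)\cdot(\mathbf w(x)-\mathbf w(y))F(x)F(y)\,dx\,dy .$$
This equals $\int F\,(K_\nu*F)\cdot\mathbf w$ when the unsymmetrized double integral converges absolutely. The symmetrized kernel is bounded, and $\int_{|y|>R}|F|/|y|\le C\|F\|R^{-a}$. So $\mathcal B_\nu(F,\mathbf w)$ is jointly continuous in $\nu\ge0$ and $F$. By mollification, $\mathcal B_0(F,\cdot)$ is the vector distribution
$$\Big(\partial_1(U_1U_2)-\tfrac12\partial_2(U_1^2-U_2^2),\ -\partial_2(U_1U_2)-\tfrac12\partial_1(U_1^2-U_2^2)\Big).\tag{2.5}$$
It follows that $\Omega\in\mathcal M$ is a solution with datum $g$ provided that
$$\Omega=T_g(\Omega),\qquad \mathcal B_0(\Omega,\nabla\phi)=\int\Omega\,(\beta y\cdot\nabla\phi+\delta\phi)\quad\text{for all }\phi\in C_c^\infty(\mathbb R^2).\tag{2.6}$$
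Indeed, the second identity is the curl of (1.1). The first gives $\omega(t)\to\omega_g$ in $L^1_{\rm loc}$ with bounded norm, and hence $u(t)\to K*\omega_g$ in $L^2_{\rm loc}$.

**Two planar identities.** Since $V=\nabla^\perp q-2\beta y_2e_2$,
$$dq=2\beta y_2\,dy_1\quad\text{along trajectories of }V.\tag{2.7}$$
Next, let $D$ be a Cartesian or polar rectangle, and let $\chi\ge0$ vanish on two opposite sides. Let $\gamma$ be a simple arc in $D$ joining these sides. Let $S$ be one of the other sides, with the same orientation. Green's theorem gives, for any smooth field $W$,
$$\Big|\int_\gamma\chi W\cdot dy-\int_S\chi W\cdot dy\Big|\le\int_D\big(\chi|\operatorname{curl}W|+|\nabla\chi||W|\big).\tag{2.8}$$
Note that $V\cdot dy\ge0$ along trajectories.

## 3. A background with strong strain

In this section $b\le1/50$, constants depend only on $a$, and $\epsilon>0$ is small depending on $a$.

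Fix a smooth odd $g_0$ whose restriction to $[0,\pi/2]$ is supported in $[\epsilon,2\epsilon]$, takes values in $[-2/\epsilon,0]$, and has integral $-1$. It describes two thin jets aimed at the origin. Put
$$G=\|\omega_{g_0}\|\le C\epsilon^{-b/2},\qquad R=1/\epsilon,\qquad \mathcal K=\{F\in\mathcal M:\ F\le0\text{ in }Q,\ \|F\|\le G\}.$$
The heat semigroup preserves $\mathcal K$, and $T_{g_0}$ maps $\mathcal M$ into $\mathcal K$. For each $\nu>0$, the Schauder–Tychonoff theorem gives a *regularized solution*
$$\Omega_\nu=T_{g_0}(e^{\nu\Delta}\Omega_\nu).$$
A *background* is any limit of regularized solutions along a sequence $\nu\to0$. Backgrounds exist, and they satisfy (2.6) by (2.4) and continuity.

**Proposition 3.1.** *Every background vanishes near the whole $y_1$-axis, including the origin. The function $m(x)=-U_1(x,0)$ satisfies $m'(0)\ge\epsilon^{-1/5}$.*

The hyperbolic corner geometry is familiar from Kiselev–Šverák [KS]. We need two lemmas. Call $Y_\theta$ *vortical* if $\theta\in[\epsilon,2\epsilon]$.

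**Lemma 3.2.** *Let $F=e^{\nu\Delta}(\Omega+\zeta)$, where $\nu>0$, $\Omega\in\mathcal K$, $\zeta\in\mathcal M$ and $\|\zeta\|\le1$.*

*(a) Every point of a vortical trajectory of $V[F]$ with $|y|\ge R$ has $\epsilon/2<\arg y<3\epsilon$.*

*(b) There is $C_0=C_0(a)$ with the following property. Let $0<x\le1$, $L=1/(\epsilon x)$ and $\eta=\exp(-C_0\log^2L)$. If $\|\zeta\|\le\eta$, no vortical trajectory meets $[x,R]\times[0,\eta]$.*

*Proof.* The field $V$ is smooth, so these trajectories are simple curves in $Q$.

(a) First, no trajectory crosses $\{\rho/2<|y|<\rho\}$ outward when $\rho\ge R$. Otherwise, (2.8) with $W=U$ and a radial bump $\chi$, together with (2.1), would give
$$c\rho^2\le\int_\gamma\chi U\cdot dy\le C(G+1)\rho^b,$$
which is false.

Now suppose that $Y_\theta$ first meets the set $\{|y|\ge R,\ \arg y\notin(\epsilon/2,3\epsilon)\}$ at $p$. Until then it stays in $|y|\ge|p|/2$. In polar coordinates, the form $d\vartheta+d\psi/(\beta r^2)$ vanishes along trajectories and along the axes. Its exterior derivative is bounded by $C|U|r^{-3}$.

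Take the arc of $Y_\theta$ from its last crossing of a very large circle up to $p$. Close it by the circular arc from $p$ to an axis within the forbidden set, then by that axis and the large circle. Apply Green's theorem and let the large radius tend to infinity. This gives
$$|\arg p-\theta|\le C(G+1)R^{-1-a}<\epsilon/2,$$
a contradiction.

(b) Call a point $(t,h)$ *$\sigma$-low* if $q\le\sigma$ on $\{t\}\times[0,h]$. By (2.1), every point of $[x,R]\times[0,\eta]$ is $\sigma_0$-low, where $\sigma_0=L^C\eta^b$. We may also assume that $\psi\ge-\sigma_0$ on $Q\cap B_{4R}$.

*Claim.* Let $x\le t\le R$ and $\sigma_0\le\sigma\le L^{-C_1}$, with $C_1$ large. If a vortical trajectory has a $\sigma$-low point $(t,h)$, then it has an $L^C\sigma$-low point with abscissa in $[1.01t,1.02t]$.

We have $q\ge\beta y_1y_2-\sigma$, so $h\le4\sigma/t$. Put $H=20\sigma/t$ and $D=(0.99t,1.02t)\times(0,H)$. Follow the trajectory backward until it first meets $\partial D$, at a point $p$.

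Suppose $p$ is on the top. Follow the trajectory from $p$ to its first hit of $\{t\}\times[0,h]$, and then go straight down. This is a crosscut of $D$. Closing it along $\partial D$ shows that $|\int y_2\,dy_1|\le2|D|$ on it. By (2.7),
$$0.99\beta tH-\sigma\le q(p)\le\sigma+0.12\beta tH,$$
which is false.

Suppose $p$ is on the left side. Then the trajectory crosses $(0.99t,t)\times(0,H)$ from left to right. On the axis, the contribution of $\Omega$ to $V_1$ is nonpositive. So (2.8) with $W=V$ and a bump $\chi(y_1)$ gives
$$0\le-ct^2+C\eta t^b+L^C\sigma^{b/2},$$
which is false for large $C_1$.

So $p$ is on the right side. By (2.1) and averaging, some $t'\in[1.01t,1.02t]$ satisfies $\int_0^H|V_1(t',y_2)|\,dy_2\le L^C\sigma$. Since $\partial_2q=-V_1$, the claim follows.

After at most $C\log L$ applications the abscissa exceeds $R$. Throughout, $\sigma\le e^{C\log^2L}\eta^b\le L^{-C_1}$ if $C_0$ is large. The last point has height at most $4\sigma/R$, contradicting (a). ∎

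**Lemma 3.3.** *Every background satisfies $\int_E|U|^2\le C(\epsilon^{1/2}+\epsilon^4|E|)$ for all bounded measurable $E$.*

*Proof.* Write a regularized solution in physical variables, so that $u=K_{\nu t^{2\beta}}*\omega$. Split $\omega=\omega_{\rm in}+\omega_{\rm out}$ according to whether the initial radius is below or above $R_1=\epsilon^{-4}$. Split $u$ accordingly.

We have $|\omega_{\rm out}|\le2\epsilon^{-1}R_1^{-1-a}$ and $\|\omega_{\rm out}\|\le G$. Splitting the Biot–Savart integral at distance $R_1$ gives
$$\|u_{\rm out}\|_\infty\le C\epsilon^{-1}R_1^{-a}\le C\epsilon^2,\qquad [u_{\rm out}]_{C^{1-b/2}}\le C\epsilon^{-1}R_1^{-1-a+b/2}.$$
The function $\omega_{\rm in}(t)$ has zero mean and $L^1$ norm at most $CR_1^b$. It has compact support, because $|u|\le C_\nu t^{\beta-1}$. Let
$$\mathsf E(t)=\tfrac12\|K_{\nu t^{2\beta}/2}*\omega_{\rm in}\|_2^2=\tfrac12\iint\mathcal G_t(x-y)\,\omega_{\rm in}(x)\omega_{\rm in}(y),$$
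where $\mathcal G_t=e^{\nu t^{2\beta}\Delta}(-\frac1{2\pi}\log|\cdot|)$.

Differentiate along the flow. The kernel $\partial_t\mathcal G_t$ is negative definite. The field $u_{\rm in}$ contributes nothing, since it is orthogonal to $\nabla\mathcal G_t*\omega_{\rm in}$. Therefore
$$\mathsf E'\le C[u_{\rm out}]_{C^{1-b/2}}\iint\frac{|\omega_{\rm in}(x)\omega_{\rm in}(y)|}{|x-y|^{b/2}}\le C\epsilon^{-2}R_1^{3b-2}\le C\epsilon^5 .$$
The energy is continuous at $t=0$, since $\omega_{\rm in}$ is continuous in $L^p$ for some $p>1$.

The Green function of $Q$ is at most $\frac1{4\pi}\log(1+4x_2y_2/|x-y|^2)$. On the initial support, at radii $r,r'$, this is at most $C(\epsilon^2rr')^{1/3}|r-r'|^{-2/3}$. Hence
$$\mathsf E(0)\le C\epsilon^{2/3}R_1^{2b}\le C\epsilon^{1/2}.$$
Thus $\|u_{\rm in}(1)\|_2^2\le2\mathsf E(1)\le C\epsilon^{1/2}$. Let $\nu\to0$. ∎

*Proof of Proposition 3.1.* Let $\Omega_\nu\to\Omega$. Let $\psi_\nu,q_\nu,V_\nu$ be the fields of $e^{\nu\Delta}\Omega_\nu$. On $Q$ put $\mu=-\Omega\,dy$ and $\mu_\nu=-\Omega_\nu\,dy$. By Lemma 3.2, $\Omega$ vanishes near the open half-axis, so $m\ge0$ is smooth on $(0,\infty)$. Fix a dyadic number $\rho_*\asymp\epsilon^{C_2}$, with $C_2$ large.

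**Step 1: much vorticity lies above the diagonal.** Let $\phi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\phi'<0$ on $(1,2)$. Put $M(x)=\int\phi(y_1/x)\,d\mu$.

By Lemma 3.2, the restrictions of the $\mu_\nu$ to $x\le y_1\le2x$ are supported in a fixed compact subset of $\{0<y_2\le R+2x\}$. Use $\phi(y_1/x)$ in (2.4) and pass to the limit using (2.5), with a cutoff in $y_2$. Let the lower edge of the cutoff tend to the axis, and bound the interior terms by Lemma 3.3. This gives
$$\delta M-\beta xM'=\frac1{2x}\int m(y_1)^2|\phi'(y_1/x)|\,dy_1+O\big(\epsilon^{1/2}(1+x^{-2})\big).\tag{3.1}$$
In particular $(x^{-b}M)'\le C\epsilon^{1/2}x^{-1-b}(1+x^{-2})$. The initial condition gives $\liminf_{x\to\infty}x^{-b}M(x)\ge c$. Integrating,
$$M(\epsilon^{1/8})\ge c\,\epsilon^{b/8}.$$

For $x\le1$ we have $M'\ge0$ and $M\le G(2R)^{b/2}\le C\epsilon^{-b}$. So (3.1) and Cauchy–Schwarz give, for $\rho\le1/4$,
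$$\int_{\rho/2}^{4\rho}m\le C(\rho\epsilon^{-b/2}+\epsilon^{1/4}).$$
Integrate $\mu=\partial_2U_1-\partial_1U_2$ against a cutoff at scale $\rho$, and use Lemma 3.3 again:
$$\mu\{\rho<y_1\le2\rho,\ y_2\le y_1\}\le\int_{\rho/2}^{4\rho}m+C\|U\|_{L^2((0,4\rho)^2)}\le C(\rho\epsilon^{-b/2}+\epsilon^{1/4}).$$
Also $\mu(B_{2\rho_*})\le CG\rho_*^b\le\epsilon$. Summing over dyadic $\rho\in[\rho_*,2\epsilon^{1/8}]$, the contribution to $M(\epsilon^{1/8})$ from below the diagonal is $O(\epsilon^{1/8-b/2})$. Therefore
$$\mu\{y_2>y_1\}\ge c\,\epsilon^{b/8}.\tag{3.2}$$

**Step 2: crossing the diagonal requires large strain.** Put $W_\rho=[\rho/2,4\rho]^2$ and $A_\rho=\min_{W_\rho}\psi$. The weak Harnack inequality and the minimum principle for positive superharmonic functions give
$$\int_{W_\rho}\big(|\Delta\psi|+\rho^{-1}|\nabla\psi|\big)\le CA_\rho,\qquad \psi\ge c\rho^{-2}A_\rho\,y_1y_2\ \text{ on }(0,\rho)^2.\tag{3.3}$$
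The same inequalities hold for $\psi_\nu$, whose minima converge to $A_\rho$. By Lemma 3.3, $A_\rho\le C\epsilon^{1/4}$ for $\rho\le R$.

Let $\tau(\theta)\le\infty$ be the first time at which a vortical trajectory of $V_\nu$ meets the diagonal. By (2.3),
$$\mu_\nu\{y_2>y_1\}\le b^{-1}\int|g_0|e^{-\delta\tau}\,d\theta.\tag{3.4}$$
We sort the labels by the hitting point $(t,t)$. By Lemma 3.2(a), $t<R$.

A trajectory with $t<\rho_*$ has travelled a distance at least $\rho_*$ inside $B_{4\rho_*}$. By (2.3) and (2.1), the integral of $e^{-2\beta\tau}$ over these labels is at most
$$C\rho_*^{-1}\int_{B_{4\rho_*}}|V_\nu|\le CG\rho_*^b .$$
By Jensen's inequality, their contribution to (3.4) is at most $C(\epsilon^{-1}G\rho_*^b)^{b/2}\le\epsilon$.

Now let $\rho\le t<2\rho$. Before time $\tau$, and within $[3\rho/4,3\rho]^2$, the trajectory crosses one of the four slabs $\{3\rho/4<y_i<\rho\}$, $\{2\rho<y_i<3\rho\}$. Apply (2.8) in the intersection of this slab with $W_\rho$, with a bump $\chi$ vanishing on all four sides. By (3.3), for small $\nu$,
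$$\int\chi|V_\nu|^2ds\le C(A_\rho+\rho^2).$$
By Cauchy–Schwarz, the crossing takes time at least $c\rho^2/(A_\rho+\rho^2)$. By (2.3), these labels therefore contribute at most $C(1+A_\rho/\rho^2)\mu_\nu(W_\rho)$ to (3.4).

Let $\nu\to0$ and use (3.2) and (3.3):
$$c\,\epsilon^{b/8}\le\epsilon+C\sum_{\rho_*\le\rho\le R,\ \rho\text{ dyadic}}\big(A_\rho+A_\rho^2/\rho^2\big).$$
There are $O(\log(1/\epsilon))$ terms, so some $\rho\ge\rho_*$ has $A_\rho\ge\epsilon^b\rho$. For this $\rho$ we get $\rho\le C\epsilon^{1/4-b}$ and $A_\rho/\rho^2\ge c\epsilon^{2b-1/4}$. By (3.3), for small $\nu$,
$$\psi_\nu\ge\Lambda y_1y_2\quad\text{on }(0,\rho)^2,\qquad\Lambda=\epsilon^{-1/5}.\tag{3.5}$$

**Step 3: large strain clears the corner.** Put $H=\rho^2e^{-\sqrt\Lambda}$ and $D=\{y\in(0,\rho)^2:y_1y_2<H\}$. Choose $r>0$, independent of $\nu$, with $r^2<H$ and $q_\nu\le H$ on $B_r$. Suppose a vortical trajectory first meets $\overline B_r$ at $p'$. Follow it backward to its first point $p$ on $\partial D$. There are three cases.

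- *$p$ is on the hyperbola.* The arc from $p$ to $p'$, followed by the segment $[p',0]$, is a crosscut of $D$. Both $|D|$ and $\int_{\partial D}|y_2\,dy_1|$ are $O(H\sqrt\Lambda)$. So (2.7) and (3.5) give $\Lambda H\le q_\nu(p)\le CH\sqrt\Lambda$, which is false.
- *$p_2=\rho$.* The trajectory crosses $(0,3H/\rho)\times(\rho/2,\rho)$ downward, whereas $V_{\nu,2}(0,y_2)\ge(\Lambda-\beta)y_2$. Then (2.8) gives $c\rho^2\le\epsilon^{-C}H^{b/2}$, which is false.
- *$p_1=\rho$.* Then $p_2\le e^{-\sqrt\Lambda}$, contrary to Lemma 3.2(b) with $x=\rho\ge\rho_*$.

So $\Omega=0$ in $B_r$, and $\psi$ is harmonic there. By (3.5), $m'(0)=\partial_1\partial_2\psi(0)\ge\Lambda$. ∎

## 4. One stream feeds several different vortex configurations

Let $\Omega^*\in\mathcal K$ vanish on a truncated cone $\mathcal N=\{y_1>x_0,\ |y_2|<\alpha y_1\}$, where $x_0,\alpha>0$. With $V^*=V[\Omega^*]$, put
$$w(x)=-V_1^*(x,0)\ge\beta x,\qquad f(x)=\partial_2V_2^*(x,0)-\delta .$$
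Assume that for some $x_*>x_0$,
$$f(x_*)=0\quad\text{and $f$ is strictly decreasing near }x_*.\tag{4.1}$$
Let $\mathcal E_\kappa$ be the compact convex set of those $F\in\mathcal K$ that vanish on $\mathcal N$ and satisfy $|F-\Omega^*|_*\le\kappa$.

**Proposition 4.1.** *For every $J\ge1$ there is $b_J>0$, depending only on $J$, such that the following holds for $b<b_J$ and every such $\Omega^*$. For all sufficiently small $\kappa,d>0$ there are a nonempty compact convex metrizable set $\mathcal X$ in a locally convex space and continuous maps*
$$\zeta^1,\dots,\zeta^J:\mathcal X\to\mathcal M,\qquad\Phi:\mathcal X\times\mathcal E_\kappa^J\to\mathcal X$$
*with these properties.*

*(i) As $d\to0$, $\|\zeta^n\|\to0$ uniformly. The supports of the $\zeta^n$ in $Q$ lie in $\mathcal N$, at a distance from $\partial\mathcal N$ bounded below independently of $d$.*

*(ii) Suppose $\Phi(\mathbf x,F^1,\dots,F^J)=\mathbf x$. Then there is a single smooth odd $h$ such that, for every $n$, the functions $\zeta=\zeta^n(\mathbf x)$ and $F=F^n$ satisfy $\zeta=T_h(F+\zeta)$ and*
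$$\mathcal D(\phi):=\mathcal B_0(\zeta,\nabla\phi)+\int\zeta\,(V[F]\cdot\nabla\phi-\delta\phi)=0\quad\text{for all }\phi\in C_c^\infty(\mathbb R^2).\tag{4.2}$$
*Moreover, $\zeta^n(\mathbf x)$ is essentially unbounded near exactly $n$ points of $Q$.*

The proof occupies this section. By the symmetry $F\mapsto F(\cdot/\lambda)$, $g\mapsto\lambda^{1+a}g$, we may assume $w(x_*)=1$. Choose $0<\ell\le b$ such that the *window* $[x_*-\ell,x_*+\ell]$ lies in $(x_0,\infty)$, $f$ is strictly decreasing on it, and $|w-1|\le b$ on it.

**Constants.** In this section, $c$, $C$, $O(\cdot)$ and $\asymp$ involve constants depending only on $J$. Constants in $O_*(\cdot)$ may also depend on $a,\mathcal K,\Omega^*,\mathcal N,\ell$. With all of these fixed, $o(1)$ tends to zero as $\kappa,d\to0$, uniformly over all states. In particular, we may assume $|o(1)|\le b$.

### 4.1 The model pair

Identify $\mathbb R^2$ with $\mathbb C$. A pair of point vortices at rest in a unit stream has stream function
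$$\Psi_0(z)=z_2+2\log\frac{|z-i|}{|z+i|}.$$
Its only critical points are $\pm\sqrt3$. Let $(r,\vartheta)$ be polar coordinates about $i$. Put $B=[-10,10]\times[0,10]$ and $O=\{z_2>0,\ \Psi_0<0\}$, the upper half of Kelvin's oval. Then $O\subset\{r<2\}$.

In $O$ we have $4/|z+i|^2\ge(1-e^{-z_2})/z_2\ge1/(1+z_2)$. Consequently
$$r\partial_r\Psi_0=z_2-1+\frac{4(1+z_2)}{|z+i|^2}\ge z_2>0\quad\text{in }O.\tag{4.3}$$

Put $\varepsilon_1=1/(4J(J+2))$ and $\varepsilon_2=\varepsilon_1/(4J^2)$. Fix $T$ with $(J^2+1)e^{-T}\le\varepsilon_1/4$. For small $\eta>0$, the level set $\{\Psi_0=\eta\}\cap B$ is a regular arc joining the vertical sides of $B$. Put
$$\mathcal C=\{z\in B:\Psi_0\le-4\eta\},\qquad\mathcal C'=\{z\in B:\Psi_0<-3\eta\}.$$
Fix $\eta=\eta(J)$ so small that $\mathcal C\supset\{r\le1/2\}$ and
$$|\mathcal C|\ge(1-\varepsilon_2)|O|,\qquad|\{\Psi_0<2\eta\}\cap B|\le(1+\varepsilon_2)|O|.\tag{4.4}$$

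### 4.2 The state space

Configuration $n\in\{1,\dots,J\}$ has $n$ vortices in $Q$, of nominal sizes
$$\bar d_1=\dots=\bar d_{n-1}=d,\qquad\bar d_n=(J-n+1)d .$$
Their centres $c_j=(\xi_j,d_j)$ range over the convex polytope $\mathcal P_n$ defined by
$$|d_j/\bar d_j-1|\le\sqrt b,\qquad \xi_1\le x_*+\ell/2,\qquad\xi_j-\xi_{j+1}\ge d^{5/6},\qquad\xi_n\ge x_*-\ell/2 .$$
Near $c_j$ we use the coordinate $z=(y-(\xi_j,0))/d_j$. Write $B_j,\mathcal C_j,\mathcal C_j'$ for the corresponding copies of $B,\mathcal C,\mathcal C'$, and $D_j$ for the disc $r<1/2$.

Let $\mathcal Z$ be the set of functions $Z$ supported in $\{r\le1/2\}$ with
$$0\le Z\le\sqrt b\,r^{b-2},\qquad\Big|\int_{r<\rho}Z\,dz-4\pi\rho^b\Big|\le20\sqrt b\,\rho^b\quad(0<\rho\le1/2).\tag{4.5}$$
It is convex and weak-\* compact, and it contains $2b\,r^{b-2}\mathbf 1_{r<1/2}$. With $l=\log(1/d)$, define a thin layer and an envelope:
$$\mathcal L=\{y_1>x_*-\ell,\ 0<y_2<l\,d^2y_1\},\qquad E=\frac ld\,y_1^{-1-a}\mathbf 1_{\mathcal L}+\sum_j\frac{\sqrt b}{d_j}\mathbf 1_{B_j\setminus D_j}.$$

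A *state* of configuration $n$ consists of a point of $\mathcal P_n$, functions $Z_1,\dots,Z_n\in\mathcal Z$, and a measurable $\varpi:Q\to[0,1]$. The last component carries the weak-\* topology of $L^\infty$. The vorticity of the state is the odd extension of
$$\zeta=\sum_jd_j^{-1}Z_j(z)+\varpi E .$$
Let $\mathcal X$ be the product of these $J$ state spaces. This defines the continuous maps $\zeta^n$. Scaling gives $\|\zeta^n\|=O_*(l^2d^a)$, so (i) holds.

For now fix one configuration, a state, and $F\in\mathcal E_\kappa$. Let $V,\psi,q$ be the fields of $F+\zeta$. Write $\zeta=\zeta_0+\sum_{j\ge1}\zeta_j$, where $\zeta_0$ comes from the first term of $E$ and $\zeta_j$ lives in $B_j$. Direct integration gives
$$\|K*\zeta_0\|_\infty=O_*(l^3d).$$

In $\mathcal N$, away from the centres and their reflections, $V$ is locally log-Lipschitz. So its trajectories are unique there, and the axis is invariant. By harmonicity, $V[F]-V^*=o(1)$ in $C^1$ near the window. Within the window we have
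$$V_1\le-1/2\quad\text{if }0\le y_2\le20Jd\text{ and }|y_1-\xi_j|\ge10d_j\text{ for all }j.\tag{4.6}$$
Indeed, the nearest pair contributes at most $1/10+O(\sqrt b)$, and the others contribute $o(1)$.

### 4.3 Motion inside a vortex

In $B_j$ we have
$$V=\nabla_z^\perp\Psi-\beta d_j(z-i),\qquad\Psi=\psi/d_j+\beta\xi_jz_2-\beta d_jz_1 .$$
To evaluate $K*Z_j$ at radius $r$, split $Z_j$ at radius $\min(r,1)/2$. By (4.5), replacing the inner part by a point vortex and discarding the outer part each cost $O(\sqrt b\,r^{b-1})$. Hence
$$\nabla\Psi=\nabla\Psi_0+\frac{2(r^b-1)}r\,e_r+O(\sqrt b\,r^{b-1})\quad\text{in }B.\tag{4.7}$$
So $\Psi\to\Psi_0$ in $C^1$ away from $i$ as $b\to0$. For small $b$ this has three consequences.

1. The trajectory entering $B_j$ at the level $\Psi_0=\eta$ crosses the box within $\{\eta/2<\Psi_0<2\eta\}$. We call it the *barrier*. The region below it contains $\mathcal C_j'$ and has area at most $(1+\varepsilon_2)|O|d_j^2$.
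2. On the vertical segment from the axis to $c_j$ we have $V_1>0$, and hence $q\le0$.
3. By (4.3), on $\{\Psi_0\le-\eta\}$ we have
$$c\,r^{b-1}\le\partial_r\Psi\le|\nabla\Psi|\le Cr^{b-1}.\tag{4.8}$$

Since $|\Delta\Psi|\le Cr^{b-2}$ near this last set, interior estimates also give there
$$|\nabla\Psi(z)-\nabla\Psi(z')|\le Cr^{b-1}(|z-z'|/r)^{1/2}\quad\text{for }|z-z'|\le cr.\tag{4.9}$$

**Lemma 4.2.** *A trajectory that lies on $\partial\mathcal C_j'$ at time $s_1$ winds infinitely often around $c_j$ and converges to it. For $s\ge s_1$ it stays in $B_j$, and $r(s)\asymp e^{-\beta(s-s_1)}$.*

*Proof.* We use classical averaging. For $\Psi(i)<\lambda\le-2\eta$, the level set $\Psi=\lambda$ in $\{\Psi_0\le-\eta\}$ is a graph $r=\mathsf R(\lambda,\vartheta)$. It encloses the area $\mathcal A(\lambda)=\frac12\int_0^{2\pi}\mathsf R^2d\vartheta$. By (4.8), $\mathsf R^2\asymp\mathcal A$ and $\partial_\lambda\log\mathsf R\asymp\mathsf R^{-b}$.

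At time $s_1$ we have $\Psi\le-2\eta$. Afterwards $\vartheta$ increases, and $\lambda=\Psi$ satisfies exactly
$$\frac{d\lambda}{d\vartheta}=-\beta d_j\mathsf R^2,\qquad\frac{ds}{d\vartheta}=d_j\mathsf R\,\partial_\lambda\mathsf R .$$
During one turn, the change in $\lambda$ alters $\mathsf R(\cdot,\vartheta)$ by a relative amount $O(d\mathcal A^{1/2})$. By (4.9), the increments over the turn are
$$\Delta\lambda=-2\beta d_j\mathcal A\,(1+O(\sigma)),\qquad\Delta s=d_j\mathcal A'\,(1+O(\sigma)),\qquad\Delta\log\mathcal A=\frac{\mathcal A'}{\mathcal A}\Delta\lambda\,(1+O(\sigma)),$$
where $\sigma=d^{1/2}\mathcal A^{1/4}$. Hence
$$|\Delta(\log\mathcal A+2\beta s)|\le Cd^{1/2}\mathcal A^{1/4}|\Delta\log\mathcal A|.$$
As $\mathcal A$ decreases to $0$, these errors sum to $O(d^{1/2})$. ∎

### 4.4 Which labels are captured

Let $\mathsf s(x)$ be defined by $\mathsf s'=-1/w$ and $\mathsf s(x)+\beta^{-1}\log x\to0$ as $x\to\infty$. Put
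$$s_0=\mathsf s(x_*+\ell),\qquad A=2e^{2\beta s_0}|O|d^2 .$$
We consider labels $0\le\theta\le(J^2+1)A$. For fixed $d$, the physical vorticity is bounded near $e_1$ uniformly for small times. So $Y_\theta$ is defined classically for every such label. We stop it if it reaches $y_1=x_*-\ell$. By uniqueness, it depends continuously on $\theta$, the state and $F$, and it agrees with the trajectory in (2.3) for a.e. $\theta$.

In the sector $\{y_1\ge x_*+\ell,\ 0\le y_2\le d\,y_1\}$ we have $V_1=-w(y_1)+o(1)$ uniformly. This follows from local convergence and the bound $|K*F|=O_*(|y|^{-a})$ there. Hence $q=y_2(w+o(1))$, and (2.7) gives
$$\frac d{ds}\log q=-2\beta+\frac{o(1)}{w(y_1)}.$$
Also $e^{2\beta s}q\to\beta\sin\theta\cos\theta$ as $s\to-\infty$, and $\int^\infty w^{-2}<\infty$. Integrating, we find that for $y_1\ge x_*+\ell$ the trajectory stays in the sector, with $y_2=O_*(d^2y_1)$ and $s=\mathsf s(y_1)+o(1)$. It enters the window at time $s_0+o(1)$ with
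$$q=2\beta|O|d^2\,\frac\theta A\,(1+o(1)).\tag{4.10}$$

Inside the window, (2.7) gives three rules.

- Outside the boxes, $y_2\le2q$ by (4.6). So $0\le dq/dy_1\le4\beta q$.
- If a trajectory crosses $B_j$ below the barrier, $q$ drops by $2\beta$ times the area under the trajectory. The drop is at most $2\beta(1+\varepsilon_2)|O|d_j^2$.
- If a trajectory enters $B_j$ and reaches $\mathcal C_j'$, then $q\le2\beta(1+\varepsilon_2)|O|d_j^2$ at entry.

For the last rule, follow the trajectory to its first hit of the segment below $c_j$. This hit exists by Lemma 4.2, and $q\le0$ there. Close the arc by two vertical segments and the axis, and apply Green's theorem.

In particular, all our trajectories have height $O(d^2)$ in the window outside the boxes, and they stay below every barrier.

Put $S_j=\sum_{i\le j}(\bar d_i/d)^2\le J^2$, with $S_0=0$. Let $G_j$ be the set of labels that reach $\mathcal C_j$ by time $s_0+T$.

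**Lemma 4.3.** $\big|[S_{j-1}A,S_jA]\setminus G_j\big|\le(J+2)\varepsilon_1A$.

*Proof.* By the three rules, a trajectory that reaches $\mathcal C_j'$ entered the window with
$$q\le2\beta(1+\varepsilon_2)e^{8\beta\ell}|O|\sum_{i\le j}d_i^2 .$$
By (4.10), its label is at most $(S_j+\varepsilon_1)A$.

Conversely, follow a point of $\mathcal C_j\setminus\{c_j\}$ backward. It cannot approach a centre, because $\Psi$ decreases forward in time near each centre. The same rules keep it at height $O(d^2)$ between the boxes, and below all barriers. The backward flow expands area by $e^{2\beta|s|}$, so almost every such orbit leaves the window on the right. By (4.10) and the intermediate value theorem, it is one of the $Y_\theta$.

Let $\tau_j(\theta)\ge s_0-o(1)$ be the hitting time of $\mathcal C_j$. By (4.4) and (2.3),
$$(1-\varepsilon_2)|O|d_j^2\le\frac12\int e^{-2\beta\tau_j}d\theta\le\frac12e^{-2\beta s_0}\Big((1+o(1))|G_j|+(J^2+1)e^{-T}A\Big).$$
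Thus $|G_j|\ge(S_j-S_{j-1}-\varepsilon_1)A$ for small $b$.

The sets $G_i$ are disjoint by Lemma 4.2. So $G_1,\dots,G_j$ fill $[0,(S_j+\varepsilon_1)A]$ up to measure $(j+1)\varepsilon_1A$. The first $j-1$ of them lie in $[0,(S_{j-1}+\varepsilon_1)A]$. The lemma follows. ∎

### 4.5 The common datum

Now consider all configurations at once, with external vorticities $F^1,\dots,F^J$. For $1\le k\le J$ put $I_k=[(k-1)A,kA]$. In configuration $n$, assign $I_k$ to the vortex $j=\min(k,n)$. Then $I_k\subset[S_{j-1}A,S_jA]$, and vortex $j$ is assigned exactly $\bar d_j/d$ intervals.

By Lemma 4.3 and the choice of $\varepsilon_1$, at least three quarters of the labels in $I_k$ reach their assigned $\mathcal C_j$ by time $s_0+T$ in *every* configuration. We use this overlap to choose the datum, continuously in the state.

Fix a continuous $\chi_*:\mathbb R^2\to[0,1]$ equal to $1$ on $\mathcal C$ and to $0$ outside $\mathcal C'$. Fix a continuous cutoff $\chi_k$ supported inside $I_k$ and equal to $1$ on three quarters of it. Put
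$$\gamma_k(\theta)=\chi_k(\theta)\prod_{n=1}^J\ \max_{s\le s_0+T}\chi_*\big(z(Y_\theta^n(s))\big),$$
where $z$ is the coordinate of the assigned vortex. Then $\gamma_k=1$ on a set of measure at least $A/2$.

The function $\gamma_k$ is jointly continuous in $(\theta,\mathbf x,F^1,\dots,F^J)$, hence uniformly continuous by compactness. So there is a fixed mollifier $\varrho\ge0$ such that $\tilde h_k=\varrho*(\gamma_k-\frac12)_+$ vanishes wherever $\gamma_k$ does. Define the smooth odd function $h$ on $[0,\pi/2]$ by
$$h=4\pi b\,d\,e^{\delta s_0}\sum_{k=1}^J\frac{\tilde h_k}{\int\tilde h_k}.$$
Since $\int\tilde h_k\ge A/4$, we have $0\le h\le Cb\,e^{-s_0}/d$.

For each configuration put $\zeta'=T_h(F+\zeta)$. Every trajectory carrying $\zeta'$ enters its assigned $\mathcal C_j'$ at a time in $[s_0-1,s_0+T]$. By (2.3) and Lemma 4.2,
$$\zeta'\le\frac{Cb}{d_j}\,r^{b-2}\ \text{ in }B_j,\qquad\int_{r<\rho}\zeta'\,dy=4\pi\bar d_j\,\rho^b\,(1+O(b))\quad(\rho\le1/2).\tag{4.11}$$
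For the second formula, note that the vorticity assigned to $c_j$ with time parameter at least $s$ has mass exactly $4\pi\bar d_je^{-\delta(s-s_0)}$. The comparison constant of Lemma 4.2 therefore enters only to the power $b$.

Outside the boxes, §4.4 shows that $\zeta'=O_*(d^{-1}y_1^{-1-a})$, and that $y_2=O_*(d^2y_1)$ on its support. So, for $b$ small and then $d$ small,
$$Z_j':=d_j\zeta'|_{D_j}\in\mathcal Z,\qquad 0\le\zeta'\le E\quad\text{in }Q\setminus\textstyle\bigcup_jD_j .$$
Put $\varpi'=\zeta'/E$ where $E>0$, and $\varpi'=0$ elsewhere. The functions $Z_j'$ and $\varpi'$ depend continuously on $(\mathbf x,F^1,\dots,F^J)$. Indeed, $\zeta'$ is continuous in $L^1_{\rm loc}$, and $E$ converges a.e. when the centres converge.

### 4.6 Removing the point forces

Transport alone does not give (4.2), because a point force may act at each centre. Let $\chi(r)$ be smooth, equal to $1$ for $r\le1/4$ and to $0$ for $r\ge1/2$. For any state, define the vector
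$$\mathbf f_j=(\mathbf f_{j,1},\mathbf f_{j,2})=\mathcal D\big((y-c_j)\chi(r)\big).$$
It is continuous in the state and in $F$.

We now define $\Phi$. In each configuration it replaces $(Z_j,\varpi)$ by $(Z_j',\varpi')$. It replaces $(\xi_j,d_j)_j$ by the Euclidean projection onto $\mathcal P_n$ of
$$(\xi_j+\mathbf f_{j,2},\ d_j+\mathbf f_{j,1})_j .$$

Suppose $\Phi(\mathbf x,F^1,\dots,F^J)=\mathbf x$. Then $\zeta=\zeta'=T_h(F+\zeta)$ in each configuration. In particular $\zeta$ satisfies (4.11), and its singular points in $Q$ are exactly $c_1,\dots,c_n$. Moreover,
$$\sum_j\big(\mathbf f_{j,2}\,\dot\xi_j+\mathbf f_{j,1}\,\dot d_j\big)\le0\quad\text{for every feasible direction $(\dot\xi,\dot d)$ in }\mathcal P_n.\tag{4.12}$$

**It suffices to show that all $\mathbf f_j$ vanish.** By (2.4), $\mathcal D(\phi)=0$ if $\phi$ is constant near each centre and each reflected centre. Suppose next that $\phi$ and $\nabla\phi$ vanish at a centre, and cut $\phi$ off to a disc of radius $\rho$ about it. The resulting functions are bounded in $C^2$ and tend to $0$ in $C^1$ as $\rho\to0$. By dominated convergence, their images under $\mathcal D$ tend to $0$. So $\mathcal D(\phi)$ is the sum of the terms $\mathbf f_j\cdot\nabla\phi(c_j)$ and their reflections.

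**First components.** The part of $\zeta$ in $r<1/4$ has no self-interaction in $\mathbf f_j$, because the test function is affine there. By (4.11), this part has mass $4\pi\bar d_j(1+O(b))$ and satisfies $\int r\zeta\,dy=O(bd)$. The annulus $1/4<r<1/2$ contributes $O(bd)$ to $\mathbf f_j$.

In $r<1/4$, the sum of $V[F]$ and the velocity of the rest of $\zeta$ is
$$-e_1-2\,\frac{\bar d_j}{d_j}\,\frac{(z+i)^\perp}{|z+i|^2}+O(b).$$
Therefore
$$\mathbf f_{j,1}=4\pi\bar d_j\Big(\frac{\bar d_j}{d_j}-1+O(b)\Big).$$
This is positive at $d_j=(1-\sqrt b)\bar d_j$ and negative at $d_j=(1+\sqrt b)\bar d_j$. By (4.12), $d_j$ is not an endpoint, and $\mathbf f_{j,1}=0$.

**Second components.** A unit vortex at $y$, together with its reflection in the horizontal axis, induces at $x$ the vertical velocity
$$k(x,y)=\frac2\pi\,\frac{(x_1-y_1)\,x_2y_2}{|x-y|^2|x-\bar y|^2}=-k(y,x).$$
Put
$$P_j=\int_{B_j}y_2\,\zeta_j\asymp d^2,\qquad I_{ji}=\int_{B_j}\!\int_{B_i}k(x,y)\zeta_j(x)\zeta_i(y)\,dy\,dx .$$
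Then $I_{ji}=-I_{ij}$, and $I_{ji}\asymp d^4(\xi_j-\xi_i)^{-3}$ when $\xi_j>\xi_i$. We claim that
$$\mathbf f_{j,2}=P_j\,f(\xi_j)+\sum_{i\ne j}I_{ji}+o(d^2).\tag{4.13}$$

Take $\phi=y_2\tilde\chi(z)$, where $\tilde\chi$ is even in $z_2$, equals $1$ on $[-11,11]^2$, and is supported in $[-12,12]^2$. Then $\mathcal D(\phi)=2\mathbf f_{j,2}$. On the pair formed by $\zeta_j$ and its reflection, $\nabla\phi=e_2$. So the self-interaction of this pair cancels exactly.

The external field contributes
$$\int_{B_j}\zeta_j\,(V_2[F]-\delta y_2)=P_j\,(f(\xi_j)+o(1)).$$
The other pairs in the right half-plane give $\sum_iI_{ji}$. Those in the left half-plane give $O_*(d^4)$.

It remains to bound the terms involving $\zeta_0$. Its mass in the strip $|y_1-\xi_j|\le12d_j$ is $O_*(l^2d^2)$. On that part of $\mathcal L$ we have $z_2=O_*(ld)$. The vertical velocity of the pair vanishes on the axis and is uniformly $C^{3/4}$ in $z$ nearby. So on that part of $\mathcal L$, both this velocity and $V\cdot\nabla\phi-\delta\phi$ are $O_*(d^{1/2})$. Using the antisymmetry of $k$, this part of $\zeta_0$ contributes $O_*(l^2d^{5/2})$.

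Outside the strip we have $|k(x,y)|\le Cx_2y_2|y_1-\xi_j|^{-3}$ for $x\in B_j$, and
$$\int_0^\infty y_2|\zeta_0|\,dy_2\le l^3d^3|y_1|^b .$$
So the rest of $\zeta_0$ contributes $O_*(l^3d^3)$. This proves (4.13).

**No constraint on $\xi$ is active.** Suppose that $\xi_j-\xi_{j+1}=d^{5/6}$. The points $\xi_i$ cut $[x_*-\ell/2,x_*+\ell/2]$ into $n+1$ gaps, one of length at least $\ell/(n+1)$. Translate all the vortices lying between the minimal gap and this long gap towards the long gap. This direction is feasible.

In (4.12), interactions within the moving block cancel. Those across the minimal gap are positive and total at least $cd^{3/2}$. All other terms are $O_*(d^2)$. This contradicts (4.12).

Suppose next that $\xi_1=x_*+\ell/2$. Take the maximal block $1,\dots,j$ whose consecutive gaps are at most $\ell/(4n)$, and translate it to the left. This direction is feasible. On the block, $f\le f(x_*+\ell/4)<0$. Its interaction with the other vortices is $O_*(d^4)$. So (4.13) again contradicts (4.12). The case $\xi_n=x_*-\ell/2$ is symmetric.

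Thus the centres form an interior point of $\mathcal P_n$, and (4.12) gives $\mathbf f_j=0$ for all $j$. This proves Proposition 4.1. ∎

## 5. Proof of the theorem

Put $J=N^2$ and let $b<\min(b_J,1/50)$. Fix $g_0$ as in Section 3. Let $\mathcal S\subset\mathcal K$ be the set of solutions of (2.6) with datum $g_0$. If $\mathcal S$ has at least $N$ elements, take $g=g_0$ and we are done. Assume from now on that it has fewer.

The backgrounds are then $\Omega_1^*,\dots,\Omega_k^*\in\mathcal S$, with $1\le k<N$. For each of them, Proposition 3.1 shows that $f=m'-\beta-\delta$ is real analytic on $[0,\infty)$ and positive at $0$. It tends to $-\beta-\delta$ at infinity, by Lemma 3.2(a) and (2.1). So it has a zero where it changes sign from positive to negative. By analyticity, this zero satisfies (4.1).

Choose $x_0\in(0,1)$ smaller than these $k$ zeros. By Lemma 3.2 there is $\alpha>0$ such that
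$$T_{g_0}\big(e^{\nu\Delta}(\Omega+\zeta)\big)=0\ \text{ on }\mathcal N=\{y_1>x_0,\ |y_2|<\alpha y_1\}\tag{5.1}$$
whenever $\nu>0$, $\Omega\in\mathcal K$ and $\|\zeta\|\le\alpha$. In particular, the backgrounds vanish on $\mathcal N$.

Fix $\kappa$ so small that the balls of radius $3\kappa$ about the points of $\mathcal S$ are disjoint, and that Proposition 4.1 applies to every $\Omega_i^*$. Denote the resulting objects by $\mathcal E_i,\mathcal X_i,\zeta_i^n,\Phi_i$. Let $\Pi_i:\mathcal K\to\mathcal E_i$ be the nearest-point projection for $|\cdot|_*$, which is continuous. Let $\chi_i:\mathcal K\to[0,1]$ be continuous, equal to $1$ within distance $\kappa$ of $\Omega_i^*$ and to $0$ beyond distance $2\kappa$.

For small $d$ and each $\nu>0$, apply the Schauder–Tychonoff theorem on $\mathcal K^J\times\prod_i\mathcal X_i$. It gives $\Omega^1,\dots,\Omega^J$ and $\mathbf x_1,\dots,\mathbf x_k$ with
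$$\Omega^n=T_{g_0}\big(e^{\nu\Delta}(\Omega^n+\hat\zeta^n)\big),\qquad \mathbf x_i=\Phi_i(\mathbf x_i,\Pi_i\Omega^1,\dots,\Pi_i\Omega^J),\tag{5.2}$$
where
$$\hat\zeta^n=\sum_i\chi_i(\Omega^n)\,\zeta_i^n(\mathbf x_i).$$

For small $d$ we have $\|\hat\zeta^n\|\le\alpha$. So $\Omega^n=0$ on $\mathcal N$ by (5.1), and the supports of $\Omega^n$ and $\hat\zeta^n$ are a fixed positive distance apart. By (2.4),
$$\mathcal B_\nu(\Omega^n,\nabla\phi)+\int\Omega^n\big((K_\nu*\hat\zeta^n-\beta y)\cdot\nabla\phi-\delta\phi\big)=0.\tag{5.3}$$
On the support of $\Omega^n$ we have $|K_\nu*\hat\zeta^n|\le C\|\hat\zeta^n\|$, with $C$ independent of $d$ and $\nu$. Hence every limit of $\Omega^n$ as $d,\nu\to0$ satisfies (2.6) with datum $g_0$. By compactness, for all small $d$ and $\nu$, each $\Omega^n$ lies within $\kappa$ of a point of $\mathcal S$.

That point is a background. Otherwise all $\chi_i(\Omega^n)$ would vanish, and $\Omega^n$ would be a regularized solution. But for small $\nu$, every regularized solution is within $\kappa$ of a background, and the balls are disjoint. So for each $n$ there is an index $i(n)$ with
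$$\Omega^n\in\mathcal E_{i(n)},\qquad\Pi_{i(n)}\Omega^n=\Omega^n,\qquad\hat\zeta^n=\zeta_{i(n)}^n(\mathbf x_{i(n)}).$$

Fix a small $d$. Let $\nu\to0$ along a sequence on which the indices $i(n)$ are constant and all the unknowns converge. The last display, (5.2) and (5.3) then hold with $\nu=0$.

Since $J=N^2$ and $k<N$, at least $N$ values of $n$ share one index $i$. Let $h$ be the smooth function given by Proposition 4.1(ii) for $\mathbf x_i$. For each of these values of $n$,
$$\Omega^n=T_{g_0}(\Omega^n+\hat\zeta^n),\qquad\hat\zeta^n=T_h(\Omega^n+\hat\zeta^n).$$
Adding these, and adding (5.3) to (4.2), shows that $\Omega^n+\hat\zeta^n$ satisfies (2.6) with the datum
$$g=g_0+h\in C^\infty(\mathbb S^1).$$
This solution is essentially unbounded near exactly $n$ points of $\mathcal N\cap Q$. So these $N$ solutions are pairwise distinct. ∎

**Remark.** The proof does not decide whether the final datum is $g_0$ or $g_0+h$. In the second case, Lemma 4.2 shows that the solutions differ in the number of their spirals near the axis. Distinguishing solutions by their number of spirals is what [BM, BS] proposed.
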